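\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\title[Ancient Curve Shortening Flows]{Classification of Ancient Curve Shortening Flows of Finite Entropy in Any Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the connected, properly immersed ancient curve shortening flows of finite entropy in $\R^N$, for every $N$. Such a flow either lies on the unstable manifold of a closed shrinker or is a trombone, that is, a chain of parallel lines joined by grim reapers. Trombones are parametrized by polygons in $\R^{N-1}$ with a real number attached to each edge. A classification was previously known for embedded curves in the plane. Following Stryker--Sun, we treat the coordinates as caloric functions whose growth is governed by the tangent flow at $-\infty$. As an application, every knot type is carried by an ancient flow in $\R^3$.
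\end{abstract}

\maketitle

\section{Introduction}

An immersed curve in $\R^N$ moves by curve shortening when its velocity is its curvature vector $\kappa$. If $s$ is arclength and $T=X_s$ is the unit tangent, the equation reads
\[
\partial_tX=\kappa=X_{ss}.
\]
The coordinates are therefore \emph{caloric}: they are annihilated by $\Box=\partial_t-\partial_s^2$. In this paper a flow is a smooth solution $X$ with domain $M=\R$ or $M=S^1$ which is proper on compact time intervals. We write $\Gamma_t$ for the immersed curve at time $t$.

A flow is \emph{ancient} if it exists for all sufficiently negative times, and we identify two flows that agree for all such times. Its \emph{entropy} is
\[
\sup_{t,\ p\in\R^N,\ r>0}\ (4\pi r^2)^{-\frac12}\int_{\Gamma_t}e^{-\frac{|X-p|^2}{4r^2}}\,ds.
\]
Every blow-up limit of a closed flow has finite entropy. Ancient flows of finite entropy that are embedded in the plane were recently classified by Choi--Seo--Su--Zhao \cite{CSSZ2}. Embedded plane curves obey an avoidance principle, and their strands are ordered. Neither property survives when the curve is immersed or the codimension is higher.

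Our main result removes both restrictions.

\begin{theorem}\label{thm:main}
Let $\Gamma_t\subset\R^N$ be an ancient curve shortening flow of finite entropy. Exactly one of the following holds.
\begin{enumerate}
\item[(i)] As $t\to-\infty$, the curves $\Gamma_t/\sqrt{-t}$ converge smoothly to a closed shrinker $\Sigma$, at the rate $O(|t|^{-\delta})$ for some $\delta>0$. After a parabolic dilation the flow belongs to the unstable manifold of $\Sigma$, a family whose number of parameters is the Morse index of $\Sigma$.
\item[(ii)] The flow is a trombone.
\end{enumerate}
\end{theorem}

The closed shrinkers are the circles and the Abresch--Langer curves \cite{AL}, possibly multiply covered. A \emph{trombone} is described by a \emph{pattern}: a unit vector $a$, a polygon $p_1,\dots,p_m$ in $a^\perp$, and a real number $c_j$ for each edge. As $t\to-\infty$, the flow converges exponentially to the parallel lines $\R a+p_i$, joined at alternate ends by grim reapers. The numbers $c_j$ locate the grim reapers along the lines. The precise definition is in \S2. The next theorem completes the classification.

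\begin{theorem}\label{thm:exist}
For every pattern there is exactly one trombone. Its entropy is the number $m$ of vertices.
\end{theorem}

In particular, every noncompact ancient flow of finite entropy stays within bounded distance of a line and is determined by finitely many numbers. The diameter of a closed one grows, as $t\to-\infty$, like a positive multiple of either $\sqrt{-t}$ or $-t$.

In the plane, a closed embedded ancient flow of finite entropy is convex \cite{CSSZ2}. In space there is no topological restriction at all.

\begin{corollary}\label{cor:knots}
Every knot type is represented, for all sufficiently negative times, by an embedded ancient curve shortening flow of finite entropy in $\R^3$.
\end{corollary}

\subsection{Ancient Flows of Curves}
The convex ancient flows in the plane are the line, the shrinking circle, the paper clip and the grim reaper, by Daskalopoulos--Hamilton--Sesum \cite{DHS} and Bourni--Langford--Tinaglia \cite{BLT}. Angenent--You \cite{AY} constructed planar trombones by gluing grim reapers. For embedded planar flows of finite entropy, Choi--Seo--Su--Zhao proved uniqueness of the tangent flow at $-\infty$ in \cite{CSSZ1}, and Su--Zhao \cite{SZ} related entropy to total curvature. The classification in \cite{CSSZ2} states that such a flow is convex or is a graphical trombone.

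In higher codimension, the solitons were studied by Altschuler--Altschuler--Angenent--Wu \cite{AAAW}. Colding--Minicozzi \cite{CM} bounded the codimension of an ancient flow by its entropy. Stryker--Sun \cite{SS} bounded it by that of a compact tangent flow at $-\infty$, assuming a rate of convergence. The torus curves of \cite{AAAW,SS} belong to alternative (i).

Once the dichotomy is known, alternative (i) is a local problem of the kind treated by Epstein--Weinstein \cite{EW} and Choi--Mantoulidis \cite{CMa}, and our argument for it is standard. The substance of the paper is alternative (ii).

\subsection{Strategy of the Proof of the Classification}
We take from \cite{SS}, which builds on \cite{CM}, the following principle. The coordinates transverse to the tangent flow at $-\infty$ are caloric functions of sublinear growth. The spectrum of the drift Laplacian on the tangent flow dictates which growth rates they can have, and a Liouville theorem then makes the flow rigid.

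In our setting the tangent flow is a line of multiplicity $m$. It is noncompact, and no rate of convergence is given. The eigenvalues $0$ and $\frac12$ both have multiplicity $m$. The first describes parallel sheets. The second describes sheets that meet at a small angle, and growth estimates alone allow this angle to decay arbitrarily slowly.

We exclude the second mode by total curvature. If the sheets are joined by $k$ turns, we prove that the total curvature is at most $\pi k$, with no error term. By Fenchel's theorem, two diverging sheets need a turn of more than $\pi$ to meet again. So the constant mode dominates, and the transverse coordinates grow more slowly than any power. The turns must then recede so quickly that each sheet converges to a line.

Two further ideas are borrowed. The division of the curve into sheets, fingers and tails by the critical points of a distance function is modeled on \cite{CSSZ1}. The recognition of a translator by comparing its angle with a coordinate function comes from Lotay--Schulze--Sz\'ekelyhidi \cite{LSS}.

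\subsection{Organization of the Paper}
Section 2 constructs the trombones and proves Theorem \ref{thm:exist} and Corollary \ref{cor:knots}. Section 3 contains the total curvature bound and the growth estimate. Section 4 deduces Theorem \ref{thm:main}.

\section{Trombone curves}

A \emph{pattern} consists of a unit vector $a\in\R^N$, points $p_1,\dots,p_m\in a^\perp$, and real numbers $c_1,\dots,c_k$. It is either \emph{open}, with $k=m-1$, or \emph{closed}, with $m$ even, $k=m$ and $p_{m+1}=p_1$. We require only that $p_j\ne p_{j+1}$ for $1\le j\le k$. The polygon may cross or retrace itself.

Write points of $\R^N$ as $xa+y$ with $y\in a^\perp$, and set $v_j=\pi/|p_{j+1}-p_j|$. Let $G_j(t)$ be the grim reaper
\[
x=(-1)^{j+1}\Big(c_j-v_jt+\frac{\log\cos\theta}{v_j}\Big),\qquad
y=\frac{p_j+p_{j+1}}2+\frac\theta\pi(p_{j+1}-p_j),
\]
where $|\theta|<\pi/2$. For very negative $t$, its part in $\{|x|\le2\}$ consists of two exponentially small graphs over $\R a+p_j$ and $\R a+p_{j+1}$. Multiply these graphs by a fixed cutoff that vanishes for $|x|\le1$ and equals $1$ for $|x|\ge2$, and keep only the part of $G_j(t)$ where $(-1)^{j+1}x\ge0$. Concatenate the resulting arcs. In the open case, continue the two free ends as half-lines; for $m=1$ take the line $\R a+p_1$. This gives a smooth immersed \emph{model} $\widehat\Gamma_t$.

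A flow is a \emph{trombone} with this pattern if, for very negative $t$, it is the graph over $\widehat\Gamma_t$ of a normal field $V$ with
\[
\|V(\cdot,t)\|_{C^l}\le C_le^{\delta t}\qquad\text{for some $\delta>0$ and all $l$.}
\]
The flow determines its pattern up to relabeling and the sign of $a$. The case $m=2$ gives the grim reaper and the paper clip.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Parametrize the model so that it moves in the normal direction. Its curvature $\hat\kappa$ is uniformly bounded together with all derivatives. For some $\delta_0>0$, it solves the flow equation up to an error $O(e^{\delta_0t})$ in every $C^l$. The graph of a small normal field $V$ moves by curve shortening, up to reparametrization, exactly when
\begin{equation}\label{eq:graph}
JV:=\nabla_tV-\nabla_s^2V-\langle V,\hat\kappa\rangle\hat\kappa=\mathcal E+Q(V).
\end{equation}
Here $\nabla$ is the normal connection. Let $\|\cdot\|_{l,t}$ be the uniformly local parabolic H\"older norm of order $l+\frac12$ on the time interval $[t-1,t]$. Then $\|\mathcal E\|_{0,t}\le Ce^{\delta_0t}$, $Q(0)=0$, and
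\[
\|Q(V)-Q(W)\|_{0,t}\le C\big(e^{\delta_0t}+\|V\|_{2,t}+\|W\|_{2,t}\big)\|V-W\|_{2,t}.
\]
Fix $\delta\in(0,\delta_0)$ and put $\|V\|_l=\sup_{t\le t_*}e^{-\delta t}\|V\|_{l,t}$. We claim that $J$ is invertible, with $\|J^{-1}f\|_2\le C_\delta\|f\|_0$, for all sufficiently negative $t_*$.

Let $h\ge0$ be the norm of the curvature of the grim reapers, multiplied by the cutoff and extended by zero. The curvature of a grim reaper satisfies $\Box|\kappa|=|\kappa|^3$. So, with $v=1+\max_jv_j$,
\[
\Box h-|\hat\kappa|^2h=O(e^{\delta_0t}),\qquad|\hat\kappa|^2\le vh+O(e^{\delta_0t}).
\]
The function $\varphi_\delta=e^{\delta t}(1+vh/\delta)$ is comparable to $e^{\delta t}$, and for very negative $t$ it satisfies
\[
\Box\varphi_\delta-|\hat\kappa|^2\varphi_\delta\ge\tfrac12\delta e^{\delta t}.
\]
On the other hand, $\Box|V|\le|\hat\kappa|^2|V|+|JV|$ wherever $V\neq0$. Solve $JV=f$ with zero data at a time $t'$. The maximum principle gives $|V|\le2\delta^{-1}\|f\|_0\,\varphi_\delta$. We let $t'\to-\infty$ and use Schauder estimates to get a solution with the stated bound. If $JV=0$ and $\|V\|_2<\infty$, comparison with arbitrarily small multiples of $\varphi_{\delta/2}$ shows that $V=0$. This proves the claim.

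For very negative $t_*$, the map $V\mapsto J^{-1}(\mathcal E+Q(V))$ is a contraction of the unit ball of $\|\cdot\|_2$. Its fixed point solves \eqref{eq:graph}, and Schauder estimates bound its higher derivatives. So a trombone exists.

Given two trombones with the same pattern, choose $\delta$ below both of their decay rates. For very negative $t_*$ both lie in the unit ball, so they coincide.

Finally, a trombone has bounded length ratios, and its tangent flow at $-\infty$ is $\R a$ with multiplicity $m$. By Huisken's monotonicity formula \cite{Hu}, its entropy is $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:knots}]
Every knot has a grid diagram \cite{Cr}. This is a closed polygon $p_1,\dots,p_m$ in the plane whose odd edges lie on distinct vertical lines, whose even edges lie on distinct horizontal lines, and in which vertical edges always cross over horizontal ones. Use it as a closed pattern in $\R^3$.

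The grim reapers with $x\ge0$ lie over the odd edges, which are disjoint. Those with $x\le0$ lie over the even edges, which are also disjoint. Hence the model is embedded, has the given knot type, and has a tubular neighborhood of radius independent of $t$. For very negative $t$, the trombone is a small graph over it.
\end{proof}

\section{Growth bounds by the tangent flow at $-\infty$}

From now on $\Gamma_t$ is an ancient flow of finite entropy. After a time translation it is defined for $t\le0$. Finite entropy bounds its length in any ball of radius $r$ by $Cr$. We write $K(A)=\int_A|\kappa|\,ds$ for the total curvature of an arc.

Convex functions of $X$ are subsolutions of the heat equation. The function $|X-p|^2+2t$ is caloric, so the flow avoids shrinking balls. If $f$ is caloric, then $\Box f_s=|\kappa|^2f_s$. We also use three known results.

\smallskip\noindent
\textbf{(Z) Zero counting} \cite{An}. Let $f$ solve $\Box f=cf$, with $c$ smooth, on a continuously varying compact arc at whose ends $f\ne0$, or let $f\not\equiv0$ solve it on $S^1$. The number of zeros of $f(\cdot,t)$ is finite after the initial time and is nonincreasing. It drops strictly across any time at which there is a multiple zero.

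\smallskip\noindent
\textbf{(P) Pseudolocality} \cite[Theorem 1.5, Remarks 1.6]{INS}. Given $\eta>0$ and a bound for the length ratios, there are $\epsilon,\delta>0$ with the following property. Suppose a flow is proper in $B_1(z)$ for $0\le t\le t_1$, and at time $0$ is a single graph through $z$ with slope at most $\epsilon$. Then for $t\le\min\{t_1,\delta^2\}$ it is a graph with slope at most $\eta$ in a $\delta$-neighborhood of $z$. Interior estimates for all derivatives follow. The proof bounds the Gaussian density ratios by a number close to $1$ and applies \cite{Wh05}, so it covers immersed flows.

\smallskip\noindent
\textbf{(F) Fenchel's inequality} \cite{Mi}. A closed piecewise smooth curve has total curvature at least $2\pi$, corners included. Let an arc $A$ have initial and final tangents $T^-$ and $T^+$, and let $\nu$ be the direction from its initial point to its final point. Closing $A$ by its chord gives
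\begin{equation}\label{eq:fenchel}
K(A)\ge\angle(T^-,\nu)+\angle(\nu,T^+).
\end{equation}
Also $K(A)\ge\angle(T^-,T^+)$, even if the endpoints coincide.

\subsection{Sheets and fingers}
For a sequence $r_n\to\infty$, write $\Gamma^n_t=r_n^{-1}\Gamma_{r_n^2t}$.

\begin{lemma}\label{lem:tangent}
One of the following holds.
\begin{enumerate}
\item[(a)] $M=S^1$, and every sequence has a subsequence along which $\Gamma_t^n$ converges smoothly, for $t<0$, to $\sqrt{-t}\,\Sigma$ with $\Sigma$ a closed shrinker.
\item[(b)] There is an integer $m\ge1$ such that every sequence has a subsequence along which $\Gamma^n_t$ converges locally smoothly, for $t<0$, to $m$ static lines through the origin. That is, in each ball about the origin it consists of $m$ arcs, each converging to one line. Moreover, the distance from points of $\Gamma^n_t$ to the union of the lines tends to zero locally uniformly on $\R^N\times(-\infty,0]$.
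\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Hu}, the Gaussian length $F(t)=(-4\pi t)^{-1/2}\int_{\Gamma_t}e^{|X|^2/4t}ds$ is nonincreasing, and it has a finite limit at $-\infty$. Along a subsequence, the length measures of $\Gamma^n_t$ converge to a self-similar flow \cite{Wh97}, and $\kappa-X^\perp/2t\to0$ in $L^2_{\rm loc}$ for almost every $t<0$. Call these times good.

At a good time, parametrize $\Gamma^n_t$ by arclength from a bounded sequence of points. A subsequence converges in $C^1_{\rm loc}$ to a solution of $\kappa=X^\perp/2t$. Such a solution is planar. It is either a line through the origin or bounded, and the closed solutions form countably many orbits under rotation \cite{AL}. If the limit is bounded, the length bound forces $M=S^1$, and the whole curve converges to a closed shrinker. Otherwise all limits are lines, and their number is $m=F(-\infty)$.

The two cases cannot occur for different sequences. If they did, then for every large $R$ there would be $t_n\to-\infty$ with $\max_{\Gamma_{t_n}}|X|=R\sqrt{-t_n}$. Take $r_n^2=-t_n$. Since $\max|X|^2+2t$ is nonincreasing, the limit is a closed shrinker. Comparing with good times on both sides of $-1$ shows that its outer radius is $R$. This contradicts countability.

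In the closed case, $\int|\kappa|^2$ is bounded at good times. The standard inequality $\frac d{dt}\int|\kappa|^2\le C(\int|\kappa|^2)^3+C$ propagates this bound for a definite time. Parabolic estimates then give smooth convergence.

In the other case, take $R$ large and good times $t_1<t_2$. For large $n$, the function $f=|X|^2+2t-R^2$ has exactly $2m$ zeros at both times. By (Z), its zeros are simple at all times in between. Hence $\{f<0\}$ consists of $m$ continuously moving arcs, each of which is a proper flow in $B_R$. Apply (P) to each arc, starting from a finite and sufficiently dense set of good times. This gives smooth convergence. The last assertion follows from avoidance of small shrinking balls disjoint from the lines.
\end{proof}

Until \S4.3 we assume case (b). Set $k=m$ if $M=S^1$ and $k=m-1$ if $M=\R$. Let $Y(p,A)$ be the number of critical points of $|X-p|^2$ on an arc $A$.

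\begin{lemma}\label{lem:critical}
Let $L\ge1$. If $t$ is sufficiently negative and $|p|\le L\sqrt{-t}$, then $|X-p|^2$ has exactly $m+k$ critical points on $\Gamma_t$. There is one minimum on each of the $m$ arcs in $B_{2L\sqrt{-t}}$, and one maximum between any two consecutive minima. Moreover, $Y(p,\Gamma_t)\le m+k$ for all $p$ and all $t<0$.
\end{lemma}

\begin{proof}
Let $|p|\le L\sqrt{-t_1}$ with $t_1$ very negative. Put $f=|X-p|^2+2t$ and $c_0=4L^2|t_1|$. For $t\le t_1/2$, the sphere $\{f=c_0\}$ has radius at least $2|p|$ and comparable to $\sqrt{-t}$. By Lemma \ref{lem:tangent}, each of the $m$ arcs crosses it exactly twice, transversally, and $f_{ss}>0$ inside it. So $f$ has exactly $m$ critical points in $\{f\le c_0\}$. The set $\{f\ge c_0\}$ consists of $k$ compact arcs, together with two unbounded arcs if $M=\R$, and these move continuously.

Fix $c>c_0$. At sufficiently early times, $f-c$ has exactly two zeros on each compact arc and one on each unbounded arc. On an unbounded arc it always has at least one zero. On a compact arc it has at least two as long as $\max f>c$. By (Z), all these zeros are simple. Hence $f$ has no critical point on an unbounded arc, and on a compact arc every critical point is a global maximum. This maximum is unique, because $f$ is not constant on any interval.

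For the last assertion, choose $t_1<t$ for which the first assertion applies to $p$, and apply (Z) to $f_s$. If $M=\R$, use as endpoints the two points of $\{f=c\}$ with $c$ arbitrarily large. As above, they remain simple zeros of $f-c$.
\end{proof}

Take $p=0$ and $t\le t_0$, where $t_0$ is a very negative time that we decrease when necessary. Denote the minima by $q_1,\dots,q_m$, in order along $M$. They satisfy $|X(q_i)|=o(\sqrt{-t})$. The arc from $q_j$ to $q_{j+1}$ is the $j$th \emph{finger}, and its maximum is its \emph{tip}. These points move continuously. At a tip, $|X|^2+2t$ is nonincreasing, and $|X|/\sqrt{-t}\to\infty$ as $t\to-\infty$.

The tips divide the curve into $m$ \emph{sheets}. The point $q_i$ divides the $i$th sheet into two \emph{half-sheets}, along each of which $|X|$ is strictly monotone. An unbounded half-sheet is a \emph{tail}.

Along a convergent sequence of rescalings, let $t_j^n$ be the time at which the $j$th tip has $|X|=2$. Then $t_j^n\to0$. For $-1\le t\le t_j^n$, let $A_j^n(t)$ be the part of the $j$th finger with $|X|\ge1$.

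\begin{lemma}\label{lem:oneline}
The $m$ lines in Lemma \ref{lem:tangent} coincide. The two half-sheets of a finger converge to the same ray, and consecutive fingers lie on opposite sides of the origin.

Suppose also that a rescaled sheet or half-sheet has no endpoint in an open ball $U$ for $t\le t^n$, where $t^n\to0$ and $r_n^2t^n\le t_0$. Then its part in $U$ converges locally smoothly to the line, uniformly for $t\le t^n$ in bounded intervals.
\end{lemma}

\begin{proof}
Each endpoint of $A^n_j(t)$ moves continuously on the unit sphere and stays close to the union of the lines. It therefore stays close to one ray. The connected set $A_j^n(t^n_j)$ lies in $\{1\le|X|\le2\}$ and is also close to the union of the lines. So the two rays coincide. The first three assertions follow.

For the last assertion, use Lemma \ref{lem:tangent} up to a small negative time, and (P) from that time until $t^n$.
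\end{proof}

In particular, $m$ is even when $M=S^1$.

\subsection{The sharp bound for total curvature}
Let $Z(v,A)$ be the number of zeros of $\langle T,v\rangle$ on a compact arc $A$. For $\psi\in C_c^\infty(\R^N)$, the area formula for the maps $(s,w)\mapsto w$ and $(s,w)\mapsto X(s)+w$ on the normal bundle gives
\begin{align*}
\int\psi(v)Z(v,A)\,dv&=\int_A\int_{T^\perp}\psi(w)\,|\langle\kappa,w\rangle|\,dw\,ds,\\
\int\psi(v)Y(Lv,A)\,dv&=\int_A\int_{T^\perp}\psi(w+X/L)\,|\langle\kappa,w\rangle-1/L|\,dw\,ds.
\end{align*}
The first identity contains Crofton's formula: $K(A)$ is $\pi$ times the average of $Z(v,A)$ over unit vectors $v$. Subtracting the two identities, for $L\ge\sup_A|X|$ we get
\begin{equation}\label{eq:crofton}
\Big|\int\psi(v)\big(Y(Lv,A)-Z(v,A)\big)\,dv\Big|\le\frac{C_\psi}{L}\Big(\operatorname{length}(A)+K(A)\sup_A|X|\Big).
\end{equation}
Letting $L\to\infty$ and using Lemma \ref{lem:critical}, we obtain the rough bound $K(\Gamma_t)\le\pi(m+k)$. We now improve it to the sharp one.

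\begin{proposition}\label{prop:total}
For $t\le t_0$ we have $K(\Gamma_t)\le\pi k$.
\end{proposition}

\begin{proof}
Choose rescalings that converge to a line $\R a$. Let $\psi\ge0$ be smooth and compactly supported in $\{\langle v,a\rangle<0\}$, and put $A_j^n=A_j^n(t_j^n)$. We first show that
\begin{equation}\label{eq:onetip}
\limsup_{n\to\infty}\int\psi(v)Z(v,A^n_j)\,dv\le\int\psi.
\end{equation}
Since $Z(-v,\cdot)=Z(v,\cdot)$, we may assume that the finger lies on the side of $+a$.

Fix $L\ge2$, and let $p=Lv$ with $v\in\operatorname{supp}\psi$. By Lemma \ref{lem:oneline}, at the endpoints of $A^n_j(t)$ we have $X\to a$ and $T\to\pm a$, uniformly for $t\in[-1,t_j^n]$. Since $\langle p,a\rangle<0$, the function $\langle X-p,T\rangle$ does not vanish there for large $n$, uniformly in $v$.

At time $-1$, the minima of $|X-p|^2$ are close to the point $\langle p,a\rangle a$, so none lies on $A^n_j(-1)$. By Lemma \ref{lem:critical}, that arc contains at most one critical point. Then (Z) gives $Y(p,A_j^n)\le1$. The arcs $A^n_j$ lie in $\overline B_2$ and have bounded length and total curvature. Apply \eqref{eq:crofton}, let $n\to\infty$, and then let $L\to\infty$. This proves \eqref{eq:onetip}.

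Next fix $t\le t_0$ and $v\in\operatorname{supp}\psi$. For $-1\le\tau\le t/r_n^2$, obtain $\Omega_\tau$ from $\Gamma^n_\tau$ by deleting the parts of the tails outside $B_1$, and deleting $A_j^n(\tau)$ for those $j$ with $\tau<t_j^n$. For large $n$, Lemma \ref{lem:oneline} shows that $\langle T,v\rangle$ has no zero on $\Omega_{-1}$ and never vanishes on $\partial\Omega_\tau$. By (Z), its number of zeros on $\Omega_\tau$ can increase only at the times $t_j^n$, and there by at most $Z(v,A_j^n)$. For large $n$, all these times precede $t/r_n^2$. Hence
\[
Z(v,\Gamma_t\cap B_{r_n})\le\sum_{j=1}^kZ(v,A_j^n).
\]
By \eqref{eq:onetip} and Fatou's lemma, $\int\psi(v)Z(v,\Gamma_t)\,dv\le k\int\psi$. Since $\psi$ is arbitrary and $Z$ is even, $Z(v,\Gamma_t)\le k$ for almost every $v$. Crofton's formula finishes the proof.
\end{proof}

\subsection{Growth of the transverse coordinates}
We can now exclude the eigenvalue $\frac12$ and obtain a rate of convergence.

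\begin{proposition}\label{prop:growth}
There is a unit vector $a$ such that, writing $X=xa+y$ with $y\perp a$, for every $\epsilon\in(0,1)$ we have
\begin{equation}\label{eq:growth}
|y|\le C_\epsilon\big(1+|x|+\sqrt{-t}\big)^\epsilon.
\end{equation}
\end{proposition}

\begin{proof}
For large $r$, define
\[
E(r)=\min_{\ell}\ \sup\{\dist(X,\ell):X\in\Gamma_t\cap\overline B_r,\ -r^2\le t\le0\},
\]
where $\ell$ ranges over all affine lines. Let $\ell_r$ be a minimizer. The function $E$ is nondecreasing, and $E(r)=o(r)$ by Lemmas \ref{lem:tangent} and \ref{lem:oneline}. We may assume that $E$ is eventually positive. The lines $\ell_r$ and $\ell_{2r}$ are both within $E(2r)$ of a sheet that crosses $B_r$. Hence
\begin{equation}\label{eq:lines}
\ell_r\text{ and }\ell_{2r}\text{ are within }C\Lambda E(2r)\text{ of each other in }B_{\Lambda r},\qquad\Lambda\ge1.
\end{equation}

Call a dyadic number $r$ \emph{admissible} if $E(2^jr)\le2^{3j/2}E(r)$ for all $j\ge0$. There are arbitrarily large admissible numbers, because $E(r)/r^{3/2}\to0$. We claim that
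\begin{equation}\label{eq:doubling}
E(r)\le2^\epsilon E(r/2)\qquad\text{for all large admissible }r.
\end{equation}
Suppose that this fails along $r_n\to\infty$. Rescale by $r_n$, put $e_n=E(r_n)/r_n$, and use coordinates $(x,y)$ whose $x$-axis is the rescaled line $\ell_{r_n}$. By admissibility and \eqref{eq:lines},
\begin{equation}\label{eq:threehalves}
|y|\le Ce_n\big(1+|X|+\sqrt{-t}\big)^{3/2}\qquad\text{on }\Gamma^n_t,\quad t\le0.
\end{equation}
On compact subsets of $\R\times(-\infty,0)$, the sheets are graphs $y=u_i^n(x,t)$ that tend to zero smoothly and solve $u_t=u_{xx}/(1+|u_x|^2)$. By interior estimates, $u_i^n/e_n$ subconverges smoothly to an ancient solution of the heat equation that grows with order at most $3/2$. Such a solution has the form $\alpha_i+\beta_ix$, with constant vectors $\alpha_i,\beta_i$.

We show that all the $\beta_i$ are equal. At time $-1$, cut each finger at $x=L$ or $x=-L$, according to its side, and consider the outer arcs. These $k$ arcs are disjoint. Suppose the $j$th one lies in $\{x\ge L\}$. Its end tangents are
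\[
T^-=(1,e_n\beta_j)+o(e_n),\qquad T^+=-(1,e_n\beta_{j+1})+o(e_n).
\]
If $\beta_{j+1}=\beta_j$, its total curvature is at least $\pi-o(e_n)$. Otherwise put
\[
d=\alpha_{j+1}-\alpha_j+L(\beta_{j+1}-\beta_j),
\]
which is nonzero for large $L$. The chord is orthogonal to the $x$-axis, and its direction tends to $d/|d|$. By \eqref{eq:fenchel}, the total curvature of the arc is at least
\[
\pi+e_n\big\langle\beta_{j+1}-\beta_j,\,d/|d|\big\rangle-o(e_n).
\]
For large fixed $L$, the inner product is positive. The fingers on the other side are symmetric. If some $\beta_{j+1}\ne\beta_j$, summing over $j$ contradicts Proposition \ref{prop:total}. So all $\beta_i$ equal one vector $\beta$.

Let $\varrho$ be the radius, and $\alpha$ the center, of the smallest ball that contains the $\alpha_i$. Looking at the points of the sheets with $x=0$ at time $-1/4$, we see that
\[
E(r_n/2)\ge(\varrho-o(1))E(r_n).
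\]
Now let $g$ be $e_n^{-1}$ times the distance to the line $y=e_n(\alpha+\beta x)$. It is a subsolution. At time $-2$, we have $g\le\varrho+o(1)$ in $B_L$. For $-2\le t\le0$, we have $g\le CL^{3/2}$ on $\partial B_L$ by \eqref{eq:threehalves}. The maximum principle gives
\[
g\le\varrho+o(1)+CL^{-1/2}(|X|^2+2t+4)\qquad\text{in }B_L,\quad-2\le t\le0.
\]
By the definition of $e_n$, the supremum of $g$ in $\overline B_1$ for $-1\le t\le0$ is at least $1$. Letting $n\to\infty$ and then $L\to\infty$ gives $\varrho\ge1$. Thus $E(r_n/2)\ge(1-o(1))E(r_n)$, a contradiction. This proves \eqref{eq:doubling}.

By \eqref{eq:doubling}, if $r$ is large and admissible, then so is $r/2$. Descending from arbitrarily large admissible numbers, we find that \eqref{eq:doubling} holds for all large dyadic $r$. Hence $E(r)\le C_\epsilon r^\epsilon$. By \eqref{eq:lines}, the directions of the lines $\ell_r$ converge to a direction $a$, with error $O(r^{\epsilon-1})$. Each $\ell_r$ passes within $E(r)$ of a fixed point of $\Gamma_0$. This gives \eqref{eq:growth}.
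\end{proof}

\section{Rigidity of ancient curve shortening flows}

We keep the coordinates of Proposition \ref{prop:growth}, and use \eqref{eq:growth} with $\epsilon=1/10$. Choose the sign of $a$ so that the odd fingers lie on the side $x>0$. Let $\xi_j(t)$ be the maximum of $(-1)^{j+1}x$ on the $j$th finger. It is nonincreasing, and $\xi_j(t)/\sqrt{-t}\to\infty$ as $t\to-\infty$. By symmetry, we give the arguments for a finger on the side $x>0$. The number $\delta>0$ may decrease from line to line.

\subsection{A Liouville theorem on the sheets}
The first lemma says that thin fingers move quickly.

\begin{lemma}\label{lem:speed}
Let $t'<t\le t_0$, $p\in a^\perp$ and $0<\omega\le\xi_j(t)/2$. Suppose that for each $\tau\in[t',t]$ we have $|y-p|\le\omega$ on the part of the $j$th finger where $x\ge\xi_j(\tau)-\omega$. Then
\[
\xi_j(t')\ge\xi_j(t)+\frac{t-t'}{2\omega}-\frac\omega2.
\]
\end{lemma}

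\begin{proof}
Let $\Phi(\tau)$ be the maximum of $f=x+|y-p|^2/2\omega$ on that part of the finger. Then $\xi_j\le\Phi\le\xi_j+\omega/2$, and the maximum is attained in the interior. At a maximum point $f_s=0$, so $|x_s|\le|y_s|$, and hence $|y_s|^2\ge1/2$. There
\[
f_t\le\Box f=-|y_s|^2/\omega\le-1/2\omega.
\]
Thus $\Phi'\le-1/2\omega$ almost everywhere, and we integrate.
\end{proof}

The second is a maximum principle that starts at $t=-\infty$.

\begin{lemma}\label{lem:PL}
For $t\le t_1\le t_0$, let $\Omega_t$ be a continuously varying arc of $\Gamma_t$, possibly unbounded, or the whole curve. Let $g$ be a subsolution on $\Omega_t$ with $g\le0$ at the endpoints and $g\le C(|X|+\sqrt{-t})^{1/10}$. Suppose that
\[
\limsup_{t\to-\infty}\ \sup\{g:X\in\Omega_t,\ |X|\le|t|^{3/5}\}\le0.
\]
Then $g\le0$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ and a very negative $t'$. The caloric function
\[
\eta+C'|t'|^{-57/50}\big(|X|^2+2(t-t')\big)
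\]
exceeds $g$ at time $t'$, at the endpoints, and near spatial infinity. So it exceeds $g$ for all $t\in[t',t_1]$. Let $t'\to-\infty$ and then $\eta\to0$.
\end{proof}

For a given sheet, let $\xi^+$ and $\xi^-$ be the values of $\xi_j$ for the fingers at its ends, on the sides $x>0$ and $x<0$. A tail is assigned the value $+\infty$.

\begin{proposition}\label{prop:sheets}
The function $y$ is bounded. There are points $p_1,\dots,p_m\in a^\perp$, with $p_j\ne p_{j+1}$ for $1\le j\le k$, and constants $c,C>0$ such that $\xi_j(t)\ge c|t|-C$ and
\begin{equation}\label{eq:sheet}
|y-p_i|\le Ce^{-c(\xi^+-x)}+Ce^{-c(\xi^-+x)}\qquad\text{on the $i$th sheet.}
\end{equation}
On $\{|x|\le|t|^{3/5}\}$, the $i$th sheet is a graph over $\R a+p_i$ with $C^1$ norm $O(e^{\delta t})$.
\end{proposition}

\begin{proof}
First, $\xi_j(t)\ge|t|^{4/5}$ for very negative $t$. Indeed, if $\xi_j(t)\le|t|$, then by \eqref{eq:growth} we may apply Lemma \ref{lem:speed} on $[t,t/2]$ with $p=0$ and $\omega=C|t|^{1/10}$.

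Put $R=|t|^{3/4}$. Up to time $t$, all tips are at a distance much larger than $R$ from the origin. By Lemma \ref{lem:oneline}, the $i$th sheet is a graph $y=u_i(x,\tau)$ for $|x|\le2R$ and $-4R^2\le\tau\le t$, with scale-invariant bounds on all derivatives. By \eqref{eq:growth}, $|u_i|\le CR^{1/10}$ there. Interior estimates for the graph equation give, at time $t$ and for $|x|\le R$,
\[
|\partial_xu_i|\le CR^{-9/10}=C|t|^{-27/40},\qquad|\partial_tu_i|\le CR^{-19/10}=C|t|^{-57/40}.
\]
The second bound is integrable in time, so $u_i(0,t)$ has a limit $p_i$ as $t\to-\infty$. By the first bound, $u_i\to p_i$ uniformly on $\{|x|\le|t|^{3/5}\}$. Lemma \ref{lem:PL} now gives $|y|\le\max_i|p_i|$ everywhere.

Apply Lemma \ref{lem:speed} with $\omega=1+\max_i|p_i|$, and set $c=1/2\omega$. We obtain
\begin{equation}\label{eq:linear}
\xi_j(t)\ge\xi_j(t_1)+c(t_1-t)-C\qquad\text{for }t\le t_1\le t_0.
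\end{equation}
In particular, $\xi_j(t)\ge c|t|-C$. Fix $t_1$, and for $t\le t_1$ consider
\[
b^\pm=\exp\big(c(\pm x-\xi^\pm(t_1))-c^2(t_1-t)\big).
\]
These are supersolutions, since $\Box b^\pm=c^2(1-x_s^2)b^\pm$. At the tip on the side $\pm x>0$ we have $\pm x\ge\xi^\pm(t)-\omega$, so \eqref{eq:linear} bounds $b^\pm$ from below there. Lemma \ref{lem:PL}, applied on the $i$th sheet to $|y-p_i|-C(b^++b^-)$, gives \eqref{eq:sheet} at time $t_1$. The $C^1$ bound follows by repeating the interior estimate for $u_i-p_i$.

Finally, suppose that $p_j=p_{j+1}=p$, with the $j$th finger on the side $x>0$. The union of sheets $j$ and $j+1$ has both ends on the side $x<0$. Applying the same barrier argument to this union, we get $|y-p|\le Ce^{-cx}$ on it. For very negative $t$, Lemma \ref{lem:speed} then applies with $\omega=C'e^{-c\xi_j(t)}<1$, and it gives
\[
\xi_j\big(t-4C'e^{-c\xi_j(t)}\big)\ge\xi_j(t)+1.
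\]
When we iterate this inequality, the time steps are summable. So $\xi_j$ is unbounded on a compact time interval, which is impossible.
\end{proof}

\subsection{Convergence to grim reapers}
It remains to identify the turns. No curvature bound is known near the tips at this stage, so we first work with the tangent vector alone.

\begin{proposition}\label{prop:tips}
In case (b) of Lemma \ref{lem:tangent}, the flow is a trombone.
\end{proposition}

\begin{proof}
Cut the curve at its $m$ points with $x=0$. In this proof, the words finger and tail refer to the resulting arcs. At the cuts, $T=\pm a+O(e^{\delta t})$. So each finger has total curvature at least $\pi-O(e^{\delta t})$. By Proposition \ref{prop:total}, each finger has total curvature $\pi+O(e^{\delta t})$, and each tail has total curvature $O(e^{\delta t})$. Together with \eqref{eq:sheet}, this shows that the tails are $O(e^{\delta t})$-close in $C^1$ to their half-lines.

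Fix a finger on the side $x>0$, and set
\[
v=\frac\pi{|p_{j+1}-p_j|},\qquad\nu=\frac{p_{j+1}-p_j}{|p_{j+1}-p_j|},\qquad\eta=\Big\langle y-\frac{p_j+p_{j+1}}2,\,\nu\Big\rangle.
\]

\smallskip\noindent\emph{Step 1: the plane of the finger.}
The tangent $T$ traces a path on the unit sphere from near $a$ to near $-a$. It crosses $a^\perp$ at some point $\nu'$. This point divides it into two paths of length $\pi/2+O(e^{\delta t})$, each joining points at distance $\pi/2+O(e^{\delta t})$. After halving $\delta$, the path therefore lies within $O(e^{\delta t})$ of the half great circle from $a$ through $\nu'$ to $-a$.

Take one point with $x=\xi_j-c|t|/2$ on each of the two half-sheets. By \eqref{eq:sheet}, the chord between them is $p_{j+1}-p_j+O(e^{\delta t})$. The arc between them has diameter $O(|t|)$, and hence length $O(|t|)$. The chord is the integral of $T$ along this arc. So its component orthogonal to $a$ and $\nu'$, and the negative part of its $\nu'$ component, are $O(|t|e^{\delta t})$. It follows that $\nu'=\nu+O(e^{\delta t})$. Thus $T$ lies within $O(e^{\delta t})$ of the half circle
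\[
H=\{-\sin\theta\,a+\cos\theta\,\nu:|\theta|\le\pi/2\}.
\]

\smallskip\noindent\emph{Step 2: the angle equals the height.}
Extend $\theta$ to a neighborhood of $H$ in the sphere as the polar angle of the projection to the plane of $a$ and $\nu$. Let $\zeta$ denote the component orthogonal to that plane, and put $\Psi=\theta^2+|\zeta|^2$. Along $H$, the spherical Hessian of $\theta$ vanishes, and that of $\Psi$ is twice the metric.

Since $\Box T=|\kappa|^2T$, every function $f$ on the sphere satisfies $\Box f(T)=-\nabla^2f(\kappa,\kappa)$. Hence, for $t\le t_1$ with $t_1$ very negative,
\[
|\Box\theta|\le Ce^{\delta t_1}|\kappa|^2,\qquad\Box\Psi\le-|\kappa|^2.
\]
Since $\eta$ is caloric, the two functions
\[
\pm(\theta-v\eta)+Ce^{\delta t_1}\Psi-C'e^{\delta t_1}
\]
are bounded subsolutions on the finger. On $\{|x|\le|t|^{3/5}\}$, both $\theta$ and $v\eta$ are $-\pi/2+O(e^{\delta t})$ on sheet $j$, and both are $\pi/2+O(e^{\delta t})$ on sheet $j+1$. For $C'$ large, Lemma \ref{lem:PL} applies. It gives $\theta=v\eta+O(e^{\delta t})$, and so
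\begin{equation}\label{eq:angle}
T=-\sin(v\eta)\,a+\cos(v\eta)\,\nu+O(e^{\delta t}),\qquad|v\eta|\le\frac\pi2+O(e^{\delta t}).
\end{equation}

\smallskip\noindent\emph{Step 3: the curvature is bounded.}
By \eqref{eq:angle} and the estimate on the tails, $T$ oscillates by at most $Cl+Ce^{\delta t}$ on any arc of length $l$. Suppose that $|\kappa|$ is unbounded on $\{t\le-n\}$ for every $n$. The usual point selection gives points at times $t_n\to-\infty$, with curvatures $K_n\to\infty$, such that $|\kappa|\le2K_n$ on their backward parabolic neighborhoods of radius $1/K_n$. By interior estimates, $T$ then turns by a definite angle on an arc of length at most $1/K_n$. This is a contradiction.

So $\kappa$ and all its derivatives are bounded for very negative times. By interpolation, the first error term in \eqref{eq:angle} is $O(e^{\delta t})$ in every $C^l$.

\smallskip\noindent\emph{Step 4: the position of the finger.}
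At a maximum point of $x$, \eqref{eq:angle} gives $\eta=O(e^{\delta t})$, and its derivative gives $x_{ss}=-v+O(e^{\delta t})$. Therefore $\xi_j'=-v+O(e^{\delta t})$ almost everywhere. Integrating, there is a constant $c_j$ with
\[
\xi_j(t)=c_j-vt+O(e^{\delta t}).
\]
In particular, the finger has length $O(|t|)$.

Measure arclength from a maximum point of $x$. Then $\eta_s=\cos(v\eta)+O(e^{\delta t})$. Let $\eta_0$ solve the same equation without the error, with $\eta_0(0)=0$. For $s\ge0$, both $v\eta$ and $v\eta_0$ lie within $O(e^{\delta t})$ of $[0,\pi/2]$, where the cosine is nonincreasing. Gronwall's inequality gives $|\eta-\eta_0|=O(|t|e^{\delta t})$. The same holds for $s\le0$.

Now integrate \eqref{eq:angle}. We start from the maximum point for $x$, and from the cut for the components orthogonal to $a$ and $\nu$. Powers of $|t|$ are absorbed by decreasing $\delta$. We find that the finger is $O(e^{\delta t})$-close in $C^1$ to the corresponding part of $G_j(t)$.

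By Step 3 and interpolation, all fingers and tails are exponentially close to the model in every $C^l$. So the flow is the trombone with pattern $(a,p_i,c_j)$.
\end{proof}

\subsection{Closed tangent flows}
Let $\Sigma$ be a closed shrinker, so that $\kappa=-X^\perp/2$. Its Jacobi operator on normal fields is
\[
L_\Sigma V=\nabla_s^2V-\tfrac12\langle X,T\rangle\nabla_sV+\langle V,\kappa\rangle\kappa+\tfrac12V.
\]
The Morse index of $\Sigma$ is the number of positive eigenvalues of $L_\Sigma$. The next lemma is closely related to the monotonicity of the period function in \cite{AL}; see also \cite{EW}. We include a proof.

\begin{lemma}\label{lem:kernel}
The kernel of $L_\Sigma$ is generated by the rotations of $\R^N$.
\end{lemma}

\begin{proof}
The operator splits into a part in the plane of $\Sigma$ and parts orthogonal to it. In each orthogonal direction, the Jacobi equation is a scalar second order equation. It is solved by the two coordinates of the plane, and these solutions come from rotations.

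In the plane, use the support function $h$ as a function of the tangent angle. After scaling, $h''+h=1/h$, and the Jacobi equation becomes
\[
\phi''+(1+h^{-2})\phi=0.
\]
For a covered circle this is $\phi''+2\phi=0$, which has no nonzero solution with period in $2\pi\mathbb N$. Otherwise $h'$ is the rotation field, and the monodromy over one period of $h$ is unipotent. If a second solution were periodic on $\Sigma$, the monodromy would have finite order, and so would be the identity. The solution $\phi$ that is even about a minimum of $h$ would then have $\phi'=0$ at both ends of the interval $I$ from that minimum to the next maximum.

Put $\chi=h\phi'-h'\phi$. It vanishes at the ends of $I$, and it satisfies $\chi'=-2\phi/h$ and $\chi''+2h^{-2}\chi=0$. Since $h'>0$ inside $I$, Sturm's separation theorem shows that $\phi$ has at most one zero there. By Rolle's theorem, $\chi$ has no zero inside $I$. The function $u=h^{-1/3}h'$ also vanishes at the ends of $I$, and a direct computation gives
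\[
u''+2h^{-2}u=\tfrac49h^{-7/3}(h')^3>0\qquad\text{inside }I.
\]
Multiplying by $\chi$ and integrating by parts gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The alternatives have different tangent flows, so they exclude each other. Case (b) of Lemma \ref{lem:tangent} gives (ii), by Proposition \ref{prop:tips}. Assume case (a), and regard $\Gamma_t/\sqrt{-t}$ as a function of $\tau=-\log(-t)$. Its normal velocity is $W=\kappa+X^\perp/2$. The function $D=F(-\infty)-F$ is nonnegative, and $dD/d\tau=\|W\|^2$ in the Gaussian $L^2$ norm.

The limit shrinkers form a compact set, and each has Gaussian length $F(-\infty)$. For very negative $\tau$, the rescaled curve is a small normal graph $V$ over one of them. By Lemma \ref{lem:kernel}, we can rotate that shrinker so that $V$ is orthogonal to the kernel of its Jacobi operator. Elliptic estimates then give
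\[
D\le C\|V\|_{W^{2,2}}^2\le C'\|W\|^2=C'\,\frac{dD}{d\tau}.
\]
So $D$ decays exponentially as $\tau\to-\infty$. By interpolation, so does $W$ in every $C^l$. Hence the rescaled flow converges exponentially in $\tau$ to a single shrinker $\Sigma$.

Its graph function over $\Sigma$ solves $\partial_\tau V=L_\Sigma V+Q(V)$, with $Q$ at least quadratic. Let $\Pi$ be the projection onto the positive eigenspaces of $L_\Sigma$. Take $\delta>0$ smaller than the decay rate of $V$ and than every positive eigenvalue. On $\tau\le0$, use H\"older norms with weight $e^{-\delta\tau}$. Eigenfunction expansion and Schauder estimates show that
\[
V\mapsto\big(\partial_\tau V-L_\Sigma V,\ \Pi V(0)\big)
\]
is an isomorphism. By the inverse function theorem, the small solutions are parametrized by the small values of $\Pi V(0)$. This family is the unstable manifold of $\Sigma$; compare \cite{CMa}. It does not depend on $\delta$ near $\Sigma$, by the uniqueness in the inverse function theorem. Our solution becomes small after a translation in $\tau$, which is a parabolic dilation of the flow. This proves (i).
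\end{proof}

\begin{remark}
The entropy assumption cannot be dropped. The helices and the rotating spirals in \cite{AAAW} are properly immersed ancient flows that belong to neither alternative. Connectedness is needed for Lemma \ref{lem:oneline}, as a union of two crossing lines shows. A disconnected flow of finite entropy is classified by applying Theorem \ref{thm:main} to each component.
\end{remark}

\end{document}
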